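# Holomorphic Morse inequalities for metrics with arbitrary singularities

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a compact complex manifold of dimension $n$ and $F$ a holomorphic vector bundle of rank $r$. Let $L$ be a line bundle with a singular metric $h_0e^{-\varphi}$, where $h_0$ is smooth and $\varphi$ is quasi-plurisubharmonic (quasi-psh). This paper compares the numbers
$$h^q_k(\varphi)=\dim H^q\big(X,L^k\otimes F\otimes\mathcal I(k\varphi)\big)$$
with integrals of the curvature current $T$.

For smooth $\varphi$, this comparison is given by the Morse inequalities of J.-P. Demailly [Dem85]. The main analytic theorem of L. Bonavero's thesis [Bon95, Théorème B] extends them to weights with analytic singularities. We remove that hypothesis, and we determine exactly the manifolds on which it can be removed.

The results known to us for non-analytic singularities assume $T\ge0$. In that case S. Boucksom [Bou02] and D. Popovici [Pop08] bounded the volume of $L$ from below by $\int T_{ac}^n$, where $T_{ac}$ is the absolutely continuous part of $T$. On Kähler manifolds, T. Darvas and M. Xia [DX24] computed the asymptotics of $h^0_k(\varphi)$. The bound $h^q_k(\varphi)=O(k^{n-q})$ is due to S. Matsumura [Mat14] in the projective case, and to H. Chen, G. Shao, W. Wang and X. Zhou [CSWZ26] in the Kähler case. For curvature of variable signature, the recent inequalities of [LMMW26, §6] still require analytic singularities.

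**The inequalities**

Following [GL22] and [BGL24], we say that $X$ has the *bounded mass property* if, for a Hermitian form $\omega$,
$$\overline{\rm vol}(\omega)=\sup\Big\{\int_X(\omega+dd^cu)^n:\ u\in C^\infty(X),\ \omega+dd^cu>0\Big\}<\infty .$$
All compact Kähler manifolds, all manifolds in Fujiki's class and all compact surfaces have this property.

**Theorem.** *Suppose that $X$ has the bounded mass property. Let $\varphi$ be any quasi-psh function, and let $\varphi_m$ be its Demailly approximations. Then, for every $q$,*
$$\lim_{m,k\to\infty}k^{-n}\big|h^q_k(\varphi)-h^q_k(\varphi_m)\big|=0 .$$
*Moreover, if $\gamma\geq0$ is a continuous $(1,1)$-form with $T\ge-\gamma$, then*
$$\sum_{j=0}^q(-1)^{q-j}h^j_k(\varphi)\le r\frac{k^n}{n!}\Big(\int_{X(\le q,T_{ac})}(-1)^qT_{ac}^n+\sum_{j=0}^q(-1)^{q-j}\mu_j\Big)+o(k^n),$$
*with equality for $q=n$. Here*
$$\mu_j=\binom nj\lim_m\int_X\big[(T_m+\gamma)^{n-j}-(T_{ac}+\gamma)^{n-j}\big]\wedge\gamma^j\ \in[0,\infty),$$
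*where $(T_m)$ is a regularization of $T$ in the sense of §3.1.*

The *residual masses* $\mu_j$ measure the curvature that $T_{ac}$ does not see. They can be taken to be zero for analytic singularities. They depend only on $T$ and $\gamma$ if $\varphi$ is bounded, or if $X$ is Kähler and $\gamma$ is smooth and closed. They cannot be omitted, even for Lipschitz metrics.

**The role of the manifold**

M. Xia and K. Zhang [XZ26] have shown that the bounded mass property can fail. Whenever it does, so do the inequalities.

**Theorem.** *If $X$ does not have the bounded mass property, there is a quasi-psh function $\varphi$ such that $k^{-n}h^1_k(\varphi)\to\infty$ for all $L$ and $F$.*

**Plan of the text**

- Section 1 recalls the results that we use.
- Section 2 proves the approximation theorem (Theorem A), which is the main step.
- Section 3 deduces the Morse inequalities (Theorem B) and computes the residual masses.
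- Section 4 shows that the hypothesis on $X$ is necessary (Theorems C and D).

## 1. Preliminaries

### 1.1. Singular metrics and multiplier ideals

Manifolds are connected, and $dd^c=\frac i{2\pi}\partial\bar\partial$. We write $\theta$ for the curvature of $h_0$, so that $T=\theta+dd^c\varphi$. The coherent ideal $\mathcal I(\varphi)$ consists of the germs $f$ with $|f|^2e^{-\varphi}\in L^1_{loc}$. For a real $(1,1)$-form $\alpha$, let $X(q,\alpha)$ be the set where $\alpha$ is nondegenerate with exactly $q$ negative eigenvalues, and let $X(\le q,\alpha)=\bigcup_{j\le q}X(j,\alpha)$.

We write $u\preceq v$ if $u\le v+O(1)$, and $u\sim v$ if also $v\preceq u$. For a nonzero coherent ideal $\mathfrak a$, let $|\mathfrak a|^2$ be the sum of the squared moduli of local generators. Then $\log|\mathfrak a|^2$ is well defined up to $\sim$. Put
$$\varphi^{(k)}=\tfrac1k\log|\mathcal I(k\varphi)|^2 .$$
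We use two facts from [Dem92, §3]. First, $\varphi\preceq\varphi^{(k)}$. Second, on a ball, the Bergman kernel function of a weight $e^{-\phi}$, with $\phi$ quasi-psh, is locally comparable to $|\mathcal I(\phi)|^2$.

**Lemma 1.1.** *Let $\sigma=a\log|\mathfrak a|^2$ with $a>0$, and let $0<c<1$. There is $k_1$ such that $\psi^{(k)}\preceq c\sigma$ for all $k\ge k_1$ and all quasi-psh $\psi\preceq\sigma$.*

**Proof.** Take a log resolution on which $\mathfrak a$ becomes $\mathcal O(-\sum a_jD_j)$ with $a_j>0$. Let $e_j$ be the order of the Jacobian along $D_j$. A local section $f$ of $\mathcal I(k\psi)$ satisfies ${\rm ord}_{D_j}f>kaa_j-e_j-1$. This is at least $ckaa_j$ for large $k$, and then $|f|^2=O(|\mathfrak a|^{2cka})$. ∎

**Definition** (compare [Dem15, §4]). A sequence $(\psi_m)$ of quasi-psh functions is *asymptotically equisingular* to $\varphi$ if:

- $\varphi\preceq\psi_m$ and $dd^c\psi_m\ge-A\omega$, with $A$ independent of $m$;
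- for every $l\geq1$ and $0<c<1$, we have $\psi_m\preceq c\varphi^{(l)}$ for all large $m$.

We denote by $\max_\tau$ a regularized maximum. It lies between $\max$ and $\max+\tau$, and it equals $\max$ where its arguments differ by at least $\tau$. It preserves common lower bounds for $dd^c$.

### 1.2. The theorems of L. Bonavero and J.-P. Demailly

A quasi-psh function has *analytic singularities* if it is locally the sum of a smooth function and $c\log\sum\lambda_j|f_j|^2$. Here $c>0$ is a fixed rational number, the $f_j$ are holomorphic, and the $\lambda_j\ge0$ are smooth. The sum may be infinite, and is comparable to $|\mathfrak a|^2$ for $\mathfrak a=(f_j)$. Curvature integrals of such a function are always taken outside its poles.

**Theorem (L. Bonavero [Bon95]).** *If $\varphi$ has analytic singularities, then for $0\le q\le n$,*
$$\sum_{j=0}^q(-1)^{q-j}h^j_k(\varphi)\le r\frac{k^n}{n!}\int_{X(\le q,T)}(-1)^qT^n+o(k^n),$$
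*with equality for $q=n$.*

**Theorem (J.-P. Demailly [Dem92, Proposition 3.7 and its proof]).** *Let $T\ge-\gamma$, with $\gamma$ continuous. There are functions $\varphi_m\ge\varphi$ with analytic singularities such that $\varphi_m\sim\varphi^{(m)}$, $\varphi_m\to\varphi$ in $L^1$, and $\theta+dd^c\varphi_m\ge-\gamma-\varepsilon_m\omega$ with $\varepsilon_m\to0$.*

By Lemma 1.1, applied with $\sigma=\varphi^{(l)}$, the sequence $(\varphi_m)$ is asymptotically equisingular to $\varphi$.

### 1.3. The bounded mass property

Call a quasi-psh function $v$ *tame* if $e^v$ is continuous and $v$ is smooth on $\{v>-\infty\}$. Tame functions are stable under $\max_1$, and $\max_1(v,-j)$ is smooth on $X$. Letting $j\to\infty$, we find that a tame $v$ with $a\omega+dd^cv\ge0$ satisfies
$$\int_{\{v>-\infty\}}(a\omega+dd^cv)^n\le a^n\,\overline{\rm vol}(\omega).\tag{1}$$

**Theorem (M. Xia, K. Zhang [XZ26]).** *The Hopf threefold $(\mathbb C^3\setminus\{0\})/\langle z\mapsto e^{-1}z\rangle$ does not have the bounded mass property.*

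## 2. Cohomology and approximation of the singularities

### 2.1. Statement of the result

**Theorem A.** *Suppose that $X$ has the bounded mass property, and let $(\psi_m)$ be asymptotically equisingular to $\varphi$. For every $q$,*
$$\lim_{m,k\to\infty}k^{-n}\dim H^q\big(X,L^k\otimes F\otimes\mathcal I(k\psi_m)/\mathcal I(k\varphi)\big)=0 .$$
*Consequently $k^{-n}|h^q_k(\varphi)-h^q_k(\psi_m)|\to0$ as $m,k\to\infty$.*

The second assertion follows from the first by the long exact sequence.

### 2.2. Proof of Theorem A

#### 2.2.1. Plan of the proof

Given $\varphi\le\psi$, we consider the weights $\max(k\varphi,k\psi-t)$ as $t\to\infty$.

a) The cohomology of $\mathcal I(k\psi)/\mathcal I(k\varphi)$ forces the Bergman measures of these weights to concentrate near the poles of $\varphi^{(k)}$.

b) A packing argument turns this into a concentration of Monge–Ampère mass.

c) Masses created at different levels of singularity can be added. Since the total is bounded, the contribution of the late levels is small.

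#### 2.2.2. Bergman kernels at scale $k^{-1/2}$

Fix $A>0$ and a smooth metric on $F$. In this section, $C$ denotes constants that depend only on $(X,\omega)$, $(L,h_0)$, $F$ and $A$. We put $E=L^k\otimes F$ and measure forms and volumes with $k\omega$. A *weight* is a quasi-psh function $\phi$ with $dd^c\phi\ge-Ak\omega$.

For $k\ge k_0$, choose finitely many charts $z_i$, with balls $B_i(s)=\{|z_i|<s\}$ for $s\le6$, such that:

- the $B_i(1/2)$ cover $X$, and each $B_i(6)$ meets at most $C$ of the $B_j(6)$;
- $C^{-1}k\omega\le dd^c|z_i|^2\le Ck\omega$;
- on $B_i(6)$, the bundle $E$ has a holomorphic frame in which its smooth metric lies between $C^{-1}$ and $C$ times the standard one.

To obtain them, dilate the charts of a fixed atlas by $\sqrt k$ around the points of a net, and remove the affine part of the local weight of $h_0$.

Every weight becomes psh on $B_i(6)$ after adding $C|z_i|^2$. Hörmander's theorem [Hör90, Theorem 4.4.2] therefore gives the following.

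**(H)** *Let $U\subset B_i(5)$ be Stein and let $\phi$ be a weight. Every $\bar\partial$-closed $E$-valued $(0,p)$-form $u\in L^2(U,e^{-\phi})$, with $p\ge1$, equals $\bar\partial v$ for some $v$ with $\int_U|v|^2e^{-\phi}\le C\int_U|u|^2e^{-\phi}$.*

Let $K_{i,\phi}$ be the Bergman kernel function of $B_i(5)$ for $e^{-\phi}$. Let $D(x)$ be the $k\omega$-ball centred at $x$ whose radius is a small constant, chosen so that $D(x)\subset B_i(s+1)$ whenever $x\in B_i(s)$ and $s\le4$.

**Lemma 2.1.** *If $x\in B_i(4)$ and $f\in\mathcal O(D(x))$, then*
$$|f(x)|^2\le CK_{i,\phi}(x)\int_{D(x)}|f|^2e^{-\phi}.$$
*In particular, $K_{j,\phi}\le CK_{i,\phi}$ on $B_i(4)\cap B_j(4)$.*

**Proof.** Take a cutoff $\chi$ supported in $D(x)$, equal to $1$ on the half ball, with $|d\chi|\le C$. Solve $\bar\partial u=f\bar\partial\chi$ on $B_i(5)$ with Hörmander's estimate for $\phi+n\log|z_i-z_i(x)|^2$. Then $u(x)=0$. So $g=\chi f-u$ is holomorphic, $g(x)=f(x)$, and $\int|g|^2e^{-\phi}\le C\int_{D(x)}|f|^2e^{-\phi}$. ∎

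We glue these kernels as in [Dem92]. Put $\chi_i=\chi_0(z_i)$, where $\chi_0$ is a fixed cutoff with values in $[0,1]$, equal to $1$ on $\{|z|\le3\}$ and supported in $\{|z|<4\}$.

**Lemma 2.2.** *Let each $\kappa_i$ be the squared norm of a nonzero holomorphic map $B_i(5)\to\ell^2$. Suppose that $\kappa_j\le C\kappa_i$ on $B_i(4)\cap B_j(4)$, and put $\kappa=\sum\chi_i^2\kappa_i$. Then $C^{-1}\kappa_i\le\kappa\le C\kappa_i$ on $B_i(4)$, and*
$$Ck\omega+dd^c\log\kappa\ge C^{-1}dd^c\log\kappa_i\quad\text{on }B_i(3)\cap\{\kappa>0\}.$$
*In particular, $\log\kappa$ is tame and $Ck\omega$-psh.*

**Proof.** The comparison follows from the covering properties. Away from the boundaries of the sets $\{\chi_j>0\}$, convexity of $\log\sum e^{x_j}$ gives
$$dd^c\log\kappa\ge\sum_{\chi_j>0}\frac{\chi_j^2\kappa_j}{\kappa}\big(dd^c\log\kappa_j+2dd^c\log\chi_j\big).$$
Each $\log\kappa_j$ is psh, and $\chi_j^2dd^c\log\chi_j=\chi_jdd^c\chi_j-d\chi_j\wedge d^c\chi_j\ge-Ck\omega$. This proves the inequality on a dense open set, and it extends by continuity. ∎

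#### 2.2.3. From cohomology to Bergman kernels

Fix $k\ge k_0$ and two $A\omega$-psh functions $\varphi\le\psi$. For $0\le t\le\infty$, put
$$\phi_t=\max(k\varphi,k\psi-t),\qquad K_{i,t}=K_{i,\phi_t}.$$
These weights decrease from $k\psi$ to $k\varphi$, so $K_{i,\infty}\le K_{i,t}\le K_{i,0}$. For finite $t$ we have $\mathcal I(\phi_t)=\mathcal I(k\psi)$. Set
$$\mathcal Q=E\otimes\mathcal I(k\psi)/\mathcal I(k\varphi),\qquad N=\dim H^q(X,\mathcal Q).$$
The next statement is a quantitative, relative version of the Cartan–Serre finiteness argument.

**Proposition 2.3.** *Let $\eta>0$ and $G_i=B_i(1)\cap\{K_{i,\infty}\le\eta K_{i,0}\}$. For all sufficiently large finite $t$,*
$$N\le C\sum_i\int_{G_i}K_{i,t}e^{-\phi_t}.$$

**Proof.** Consider the Stein coverings $\mathcal U=(B_i(2))$ and $\mathcal U'=(B_i(1))$, with intersections $U_I$ and $U'_I$. Write $\|\cdot\|_t$ for the $L^2(e^{-\phi_t})$ norm of global forms or of cochains on $\mathcal U$. For a holomorphic $E$-valued $q$-cochain $b$, put
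$$H_t(b)=\|b\|_t^2+\|\delta b\|_\infty^2 .$$
Here $\|\cdot\|_\infty$ is the $L^2$ norm for the weight $\phi_\infty$. Define $H'_t$ in the same way on $\mathcal U'$.

For finite $t$, the space $W=\{H_t<\infty\}$ does not depend on $t$, and each $H_t$ makes it a Hilbert space. A cochain with $H_t$ or $H'_t$ finite induces a cocycle of $\mathcal Q$, hence a class in $H^q(X,\mathcal Q)$.

*Step 1. If $b$ is a cochain on $\mathcal U'$ with $M^2=H'_t(b)<\infty$, its class has a representative $\tilde b\in W$ with $H_t(\tilde b)\le CM^2$.*

Let $\mathcal D_t^\bullet$ be the complex of sheaves of $E$-valued $(0,\bullet)$-forms $u$ such that $u$ and $\bar\partial u$ lie in $L^2_{loc}(e^{-\phi_t})$. By (H), it is a fine resolution of $E\otimes\mathcal I(\phi_t)$. Hence $\mathcal D^\bullet_t/\mathcal D^\bullet_\infty$ is a fine resolution of $\mathcal Q$.

Take a partition of unity $(\rho_i)$ subordinate to $\mathcal U'$, with $|d\rho_i|\le C$. Up to sign, the class of $b$ is represented in this resolution by
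$$u=\Psi(b)=\sum b_{i_0\dots i_q}\,\rho_{i_0}\bar\partial\rho_{i_1}\wedge\dots\wedge\bar\partial\rho_{i_q}.$$
Since $\bar\partial u=\Psi(\delta b)$, we have $\|u\|_t+\|\bar\partial u\|_\infty\le CM$.

Put $u^0=(u|_{U_i})$. Suppose that $u^p$ is a $p$-cochain of $(0,q-p)$-forms on $\mathcal U$ with
$$\delta u^p=0,\qquad\|u^p\|_t+\|\bar\partial u^p\|_\infty\le CM.$$
By (H), solve $\bar\partial v^p=\bar\partial u^p$ with $\|v^p\|_t\le\|v^p\|_\infty\le CM$. If $p<q$, solve $\bar\partial w^p=u^p-v^p$ with $\|w^p\|_t\le CM$, and put $u^{p+1}=\delta w^p$. Then $\bar\partial u^{p+1}=-\delta v^p$, so the induction continues.

At the last stage, $\tilde b=u^q-v^q$ is holomorphic and $\delta\tilde b=-\delta v^q$. Thus $H_t(\tilde b)\le CM^2$. Modulo $\mathcal D_\infty^\bullet$, this construction is the usual Čech–Dolbeault correspondence. So $\pm\tilde b$ has the class of $b$.

*Step 2. Minimal representatives.*

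By Cartan's Theorem B, a cocycle of $\mathcal Q$ on $\mathcal U$ lifts to a cochain of $E\otimes\mathcal I(k\psi)$. The restriction of this lift to $\mathcal U'$ has finite $H'_t$. So by Step 1 the class map $W\to H^q(X,\mathcal Q)$ is onto. Its kernel $W_0$ is closed, because convergence in $W$ implies locally uniform convergence and $H^q(X,\mathcal Q)$ is Hausdorff.

Let $b^1_t,\dots,b^N_t$ be an $H_t$-orthonormal basis of the orthogonal complement of $W_0$. Each $b_t^\nu$ minimizes $H_t$ in its class. Step 1 therefore gives
$$N\le C\sum_\nu H'_t(b^\nu_t).\tag{2}$$

*Step 3. Each $b_t=b^\nu_t$ tends to $0$ locally uniformly as $t\to\infty$.*

Since $\|b_t\|_0\le1$, the family is normal. Let $b$ be its limit along a sequence $t\to\infty$. Fatou's lemma gives $\|b\|_\infty\le1$. So $b$ has values in $E\otimes\mathcal I(k\varphi)$ and belongs to $W_0$. Hence
$$\langle b_t,b\rangle_t+\langle\delta b_t,\delta b\rangle_\infty=0.$$
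The sequence $b_te^{-\phi_t/2}$ is bounded in $L^2$ and converges almost everywhere, hence weakly, to $be^{-\phi_\infty/2}$. The sequence $be^{-\phi_t/2}$ converges strongly to the same limit. Likewise $\delta b_t\to\delta b$ weakly in $L^2(e^{-\phi_\infty})$. In the limit, $\|b\|_\infty^2+\|\delta b\|^2_\infty=0$, so $b=0$.

*Step 4. Conclusion.*

Let $i$ be the first index of $I$ or of $J$. Lemma 2.1 bounds the evaluation functionals on $(W,H_t)$, so Bessel's inequality gives
$$\sum_\nu|(b^\nu_t)_I|^2\le CK_{i,t}\ \text{ on }U'_I,\qquad\sum_\nu|(\delta b^\nu_t)_J|^2\le CK_{i,\infty}\ \text{ on }U'_J .$$
The function $K_{i,\infty}e^{-\phi_\infty}$ is integrable on $B_i(1)$, since $K_{i,\infty}$ is locally comparable to $|\mathcal I(k\varphi)|^2$. On $B_i(1)\setminus G_i$ we have
$$K_{i,t}e^{-\phi_t}\le K_{i,0}e^{-\phi_\infty}\le\eta^{-1}K_{i,\infty}e^{-\phi_\infty}.$$
By Step 3 and dominated convergence, the coboundary terms in (2) tend to $0$, and so do the integrals over $U'_I\setminus G_i$. Thus $N\le C\sum_i\int_{G_i}K_{i,t}e^{-\phi_t}+o(1)$. As $N$ is an integer, the error is absorbed by doubling $C$. ∎

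#### 2.2.4. From Bergman kernels to Monge–Ampère masses

For a holomorphic map $f$ into a Hilbert space, the Fubini–Study angle
$$d_f(x,y)=\arccos\frac{|\langle f(x),f(y)\rangle|}{|f(x)|\,|f(y)|}$$
is a pseudodistance on $\{f\neq0\}$. We need Lelong's lower bound for volumes, whose constant does not depend on the dimension of the target.

**Lemma 2.4.** *Let $f$ be defined on $\{|z|<5\}\subset\mathbb C^n$, and let $|x|<1$ with $f(x)\ne0$. The integral of $\big(dd^c(|z|^2+\log|f|^2)\big)^n$ over*
$$\{y:\ |y|<2,\ f(y)\ne0,\ d_f(x,y)<\pi/12\}$$
*is at least a constant $c_n>0$.*

**Proof.** Write $f=ae+f^\perp$, where $e=f(x)/|f(x)|$ and $f^\perp\perp e$. Put $g=f^\perp/a$, so that $|g|=\tan d_f(x,\cdot)$. Let $G=(z-x,g)$ and $s_0=\tan(\pi/12)<1$. The set $\{f\neq0,\ |G|<s_0\}$ lies in the domain of integration. On it,
$$dd^c(|z|^2+\log|f|^2)=dd^c\big(|z|^2+\log(1+|g|^2)\big)\ge\tfrac14dd^c|G|^2 .$$

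Over $\{|z|<3\}$, principalize the ideal generated by the coordinates of $f$. Then $f$ becomes locally a scalar function times a nowhere vanishing holomorphic map. On this modification, $\{|G|\le s_0\}$ is compact, and $G$ is holomorphic near it and vanishes only at $x$.

Put $\Theta(s)=s^{-2n}\int_{|G|<s}(dd^c|G|^2)^n$. For regular values $s'<s<s_0$, Stokes' formula gives
$$\Theta(s)-\Theta(s')=\int_{s'<|G|<s}(dd^c\log|G|^2)^n\ge0 .$$
Since $G$ is an immersion at $x$, we have $\Theta(s')\to1$ as $s'\to0$. So $c_n=4^{-n}s_0^{2n}$ works. ∎

Put $K_t=\sum\chi_i^2K_{i,t}$, and let $Z=\{K_0=0\}$. For $0<\eta\le1$ and $t<\infty$, define the tame function
$$w=\frac1{2k}\big(\log K_t+\log(K_\infty+\eta K_0)\big).$$
It is smooth outside $Z$. Lemma 2.2 applies to both terms. It gives a constant $\Lambda$, with the same dependence as $C$, such that $w$ and all the functions $\frac1k\log K_t$ ($0\le t\le\infty$) are $\Lambda\omega$-psh, and
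$$dd^c\Big(|z_i|^2+\log\big(K_{i,t}(K_{i,\infty}+\eta K_{i,0})\big)\Big)\le Ck(\Lambda\omega+dd^cw)\quad\text{on }B_i(3)\setminus Z.\tag{3}$$

**Proposition 2.5.** *For every $\eta\in(0,1]$ and all sufficiently large finite $t$,*
$$N\le Ck^n\int_{\Gamma}(\Lambda\omega+dd^cw)^n,\qquad\text{where }\ \Gamma=\{K_\infty\le C\eta K_0\}\setminus Z .$$

**Proof.** Fix $i$. Let $f_t:B_i(5)\to\ell^2$ be given by an orthonormal basis of the Bergman space of $\phi_t$, so that $|f_t|^2=K_{i,t}$. Put
$$g=(f_\infty,\sqrt\eta\,f_0),\qquad\Phi=f_t\otimes g.$$
Since $\cos d_\Phi=\cos d_{f_t}\cos d_g$, we have $d_\Phi\ge\max(d_{f_t},d_g)$.

Let $y_1,\dots,y_s\in G_i\setminus Z$ have mutual $d_\Phi$-distances at least $\pi/6$. The sets
$$\{y\in B_i(2)\setminus Z:\ d_\Phi(y,y_a)<\pi/12\}$$
are disjoint. By the definition of $G_i$, the angle between $g(y_a)$ and the subspace $0\oplus\ell^2$ is at most $\pi/4$. On these sets the corresponding angle for $g(y)$ is thus at most $\pi/3$, which means $K_{i,\infty}\le3\eta K_{i,0}$. By Lemma 2.2 the sets lie in $\Gamma$. Lemma 2.4 and (3) now give
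$$s\le Ck^n\int_{\Gamma\cap B_i(2)}(\Lambda\omega+dd^cw)^n .$$

The right side is finite by (1), so we may take the family $(y_a)$ maximal. Put $e_a=f_t(y_a)/|f_t(y_a)|$. Every $y\in G_i\setminus Z$ satisfies $d_{f_t}(y,y_a)<\pi/6$ for some $a$, so
$$K_{i,t}(y)\le\tfrac43\sum_a|\langle f_t(y),e_a\rangle|^2 .$$
Each function $\langle f_t(\cdot),e_a\rangle$ has norm $1$ in the Bergman space of $\phi_t$. Hence $\int_{G_i}K_{i,t}e^{-\phi_t}\le\frac43s$. Sum over $i$ and apply Proposition 2.3. ∎

#### 2.2.5. End of the proof

Let $\mathcal P$ be the set of tame $2\Lambda\omega$-psh functions. For a singularity type $\sigma$, put
$$V(\sigma)=\sup\Big\{\int_{\{v>-\infty\}}(2\Lambda\omega+dd^cv)^n:\ v\in\mathcal P,\ v\preceq\sigma\Big\}.$$
The function $V$ is nondecreasing for $\preceq$, and it is bounded by (1).

**Proposition 2.6.** *Let $\varphi\preceq\psi$ be $A\omega$-psh, let $k\ge k_0$, and let $1\le\lambda<\lambda'\le2$. Then*
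$$\dim H^q\big(X,E\otimes\mathcal I(k\psi)/\mathcal I(k\varphi)\big)\le Ck^n\big(V(\lambda\psi^{(k)})-V(\lambda'\varphi^{(k)})\big),$$
*where $C$ is independent of $\varphi,\psi,k,\lambda,\lambda'$.*

**Proof.** After adding a constant, we may assume $\varphi\le\psi$. Put
$$\beta_0=\tfrac1k\log K_0\sim\psi^{(k)},\qquad\beta_\infty=\tfrac1k\log K_\infty\sim\varphi^{(k)}.$$
For all $\eta$ and $t$ we have $\beta_\infty\le w\le\beta_0+1$.

Let $v\in\mathcal P$ satisfy $v\preceq\lambda'\beta_\infty$; one example is $\lambda'\beta_\infty$ itself. Let $S\subset\{v>-\infty\}$ be compact. Add a constant to $v$ so that $v>\lambda(\beta_0+1)+1$ on $S$. Then $v>\lambda w+1$ on $S$, whatever $\eta$ and $t$ are.

There is a constant $c_v$, independent of $\eta$ and $t$, such that on $\Gamma$
$$v\le\lambda'\beta_\infty+c_v\le\lambda w+(\lambda'-\lambda)\Big(\sup_X\beta_0+\tfrac1k\log(C\eta)\Big)+c_v .$$
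Choose $\eta$ so small that $v<\lambda w-1$ on $\Gamma$. Then choose $t$ as in Proposition 2.5.

The function $v'=\max_1(v,\lambda w)$ belongs to $\mathcal P$ and satisfies $v'\preceq\lambda\beta_0$. It equals $v$ near $S$ and $\lambda w$ near $\Gamma$, and these two sets are disjoint. Since $2\Lambda\omega+\lambda dd^cw\ge\Lambda\omega+dd^cw\geq0$, we obtain
$$V(\lambda\beta_0)\ge\int_S(2\Lambda\omega+dd^cv)^n+\frac N{Ck^n}.$$
Take the supremum over $S$ and $v$. ∎

**Proof of Theorem A.** Choose $A$ so that $\varphi$ and all the $\psi_m$ are $A\omega$-psh. The function
$$V_\infty(\lambda)=\inf_{k\ge k_0}V(\lambda\varphi^{(k)})$$
is bounded and nonincreasing on $[1,2]$. Given $\varepsilon>0$, we can therefore choose $\lambda_1<\lambda_2<\lambda_3$ in $[1,2]$ with $V_\infty(\lambda_1)-V_\infty(\lambda_3)<\varepsilon$. Next choose $l\geq k_0$ with $V(\lambda_1\varphi^{(l)})<V_\infty(\lambda_1)+\varepsilon$, and put $c=\sqrt{\lambda_1/\lambda_2}$.

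For $m\ge m_1$ we have $\psi_m\preceq c\varphi^{(l)}$. By Lemma 1.1 there is $k_1\geq k_0$, independent of $m$, such that $\lambda_2\psi_m^{(k)}\preceq\lambda_1\varphi^{(l)}$ for $k\ge k_1$. For these $m$ and $k$,
$$V(\lambda_2\psi_m^{(k)})-V(\lambda_3\varphi^{(k)})\le V(\lambda_1\varphi^{(l)})-V_\infty(\lambda_3)<2\varepsilon .$$
Proposition 2.6 bounds the dimension in Theorem A by $2C\varepsilon k^n$. ∎

## 3. Morse inequalities for arbitrary singularities

### 3.1. Regularizations and residual masses

Fix a continuous form $\gamma\ge0$ with $T\ge-\gamma$.

**Definition.** A *regularization* of $T$ is a sequence $T_m=\theta+dd^c\psi_m$ such that:

1. the $\psi_m$ have analytic singularities and are asymptotically equisingular to $\varphi$;
2. $T_m\ge-\gamma-\varepsilon_m\omega$, where $0\le\varepsilon_m\to0$;
3. $\psi_m\ge\varphi$, $\psi_m\to\varphi$ in $L^1$, and $T_m\to T_{ac}$ almost everywhere.

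The following lemma is essentially [Bou02, Theorem 2.4]. We give a proof because we must keep track of the singularity types.

**Lemma 3.1.** *Regularizations exist on every compact complex manifold.*

**Proof.** Assume $\varphi\le-1$. By Hartogs' lemma, Demailly's functions satisfy $\varphi_m\le0$ for large $m$. Put $w_m=(1-\frac1m)\varphi_m\ge\varphi_m$. This sequence has all the required properties except possibly the last one. We modify it without changing its singularities.

Let $\varepsilon>0$. Take a finite union $\Omega$ of relatively compact coordinate balls with disjoint closures, and a compact set $S\subset\Omega$ with ${\rm vol}(X\setminus S)<\varepsilon$. Take $\chi\in C^\infty(X,[-1,1])$ equal to $1$ near $S$ and to $-1$ on $\partial\Omega$. Then choose, in this order:

- $\eta\in(0,\varepsilon)$ with $\eta\,dd^c\chi\ge-\varepsilon\omega$;
- $m>1/\varepsilon$ such that $\theta+dd^cw_m\ge-\gamma-\varepsilon\omega$, and $w_m<\varphi+\eta/2$ outside a set of volume $\varepsilon$;
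- $R\ge2m\eta$ with ${\rm vol}\{\varphi_m\le-R\}<\varepsilon$.

Put $\Omega'=\Omega\cap\{\varphi_m>-R\}$ and $v=\varphi*\rho+\eta\chi$, where $\rho$ is a standard mollifier in each chart. If its radius is small, then on $\overline{\Omega'}$
$$\theta+dd^cv\ge-\gamma-2\varepsilon\omega,\qquad\varphi*\rho\le\varphi_m*\rho\le\varphi_m+\eta/2 .$$
At a point of $\partial\Omega'$, either $\chi=-1$ or $w_m\ge\varphi_m+2\eta$. In both cases $v\le w_m-\eta/2$. We may therefore define $\psi=\max_{\eta/4}(w_m,v)$ on $\Omega'$ and $\psi=w_m$ elsewhere. This function equals $w_m$ near its poles and is smooth elsewhere. It satisfies $w_m\le\psi\le w_m+2\eta$ and $\theta+dd^c\psi\ge-\gamma-2\varepsilon\omega$.

By Lebesgue's differentiation theorem, we can also arrange that $\varphi*\rho>\varphi-\eta/4$ and $|dd^c(\varphi*\rho)-(dd^c\varphi)_{ac}|<\varepsilon$ on $\Omega$, outside a set of volume $\varepsilon$. At a point of $S\cap\Omega'$ outside the exceptional sets, $v>w_m+\eta/4$, so $\psi=v$ nearby. Thus $|\theta+dd^c\psi-T_{ac}|<\varepsilon$ outside a set of volume $4\varepsilon$. Let $\varepsilon$ run through a summable sequence. ∎

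Suppose now that $X$ has the bounded mass property. By (1), applied with $a=A+1$, the integrals $\int(A\omega+dd^c\psi_m)^p\wedge\omega^{n-p}$ are bounded. Hence
$$\sup_m\|T_m^p\|_{L^1}<\infty\qquad(0\le p\le n).\tag{4}$$
By Fatou's lemma, the forms $T_{ac}^p$ are integrable. After passing to a subsequence, the *residual masses*
$$\mu_j=\binom nj\lim_m\int_X\big[(T_m+\gamma)^{n-j}-(T_{ac}+\gamma)^{n-j}\big]\wedge\gamma^j$$
exist and are finite. By (4), they do not change if $\gamma$ is replaced by $\gamma_m=\gamma+\varepsilon_m\omega$ inside the integral. Fatou's lemma then gives $\mu_j\ge0$. Clearly $\mu_n=0$.

### 3.2. Statement of the main result

**Theorem B.** *Suppose that $X$ has the bounded mass property, and let $\varphi$ be any quasi-psh function. For every $\gamma$, every regularization as above, and $0\le q\le n$:*

*(i)* $\displaystyle\ \sum_{j=0}^q(-1)^{q-j}h^j_k(\varphi)\le r\frac{k^n}{n!}\Big(\int_{X(\le q,T_{ac})}(-1)^qT_{ac}^n+\sum_{j=0}^q(-1)^{q-j}\mu_j\Big)+o(k^n)$, *with equality for $q=n$;*

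*(ii)* $\displaystyle\ h^q_k(\varphi)\le r\frac{k^n}{n!}\Big(\int_{X(q,T_{ac})}(-1)^qT_{ac}^n+\mu_q\Big)+o(k^n)$.

The case $q=n$ of (i) is an asymptotic Riemann–Roch formula. It says that $n!\,k^{-n}\chi(X,L^k\otimes F\otimes\mathcal I(k\varphi))$ converges to $r\lim_m\int_XT_m^n$.

### 3.3. Proof of Theorem B

For real $(1,1)$-forms at a point, put
$$M_q(\alpha)=\mathbf 1_{\{{\rm index}\,\alpha\le q\}}(-1)^q\alpha^n,\qquad P_q(\alpha,\gamma)=\sum_{j=0}^q(-1)^{q-j}\binom nj(\alpha+\gamma)^{n-j}\wedge\gamma^j .$$
Both are continuous. We use the inequality behind Demailly's algebraic Morse inequalities [Dem96].

**Claim.** *If $\gamma\ge0$ and $\alpha+\gamma\ge0$, then $M_q(\alpha)\le P_q(\alpha,\gamma)$, with equality for $q=n$.*

By continuity, we may assume that $\gamma>0$ and that $\alpha$ is nondegenerate, of index $p$. Let $a_l\ge-1$ be the eigenvalues of $\alpha$ relative to $\gamma$. Write $1+a_l+s$ as $a_l+(1+s)$ if $a_l>0$, and as $|a_l|s+(1+a_l)(1+s)$ if $a_l<0$. Multiplying these expressions gives
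$$(\alpha+\gamma+s\gamma)^n=|\alpha^n|\,s^p+(1+s)R(s)\,\gamma^n,$$
where $R$ has nonnegative coefficients and degree less than $n$. Dividing by $1+s$ and comparing the coefficients of $s^q$ proves the claim.

Theorem A, together with Bonavero's theorem for each $\psi_m$, gives
$$\limsup_k\frac{n!}{rk^n}\sum_{j=0}^q(-1)^{q-j}h^j_k(\varphi)\le\liminf_m\int_XM_q(T_m).\tag{5}$$
By the definition of the $\mu_j$,
$$\int_XP_q(T_m,\gamma_m)\longrightarrow\int_XP_q(T_{ac},\gamma)+\sum_{j=0}^q(-1)^{q-j}\mu_j .$$
Apply Fatou's lemma to the nonnegative forms $P_q(T_m,\gamma_m)-M_q(T_m)$. We get
$$\limsup_m\int_XM_q(T_m)\le\int_XM_q(T_{ac})+\sum_{j=0}^q(-1)^{q-j}\mu_j ,$$
which proves the inequality in (i).

For $q=n$ we have $M_n=P_n$, so $\int M_n(T_m)$ converges to the right side. Equality in (i) then follows from Theorem A and the equality in Bonavero's theorem. Finally, (ii) is the sum of the inequalities (i) for $q$ and $q-1$. ∎

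### 3.4. Computation of the residual masses

If $\varphi$ has analytic singularities, the constant sequence is a regularization, and all the $\mu_j$ vanish. Here are two more cases in which the regularization disappears from the statement.

**Proposition 3.2.**

*(a) If $\varphi$ is bounded, then*
$$\mu_j=\binom nj\int_X\big[(T+\gamma)^{n-j}-(T_{ac}+\gamma)^{n-j}\big]\wedge\gamma^j,$$
*where the powers of $T$ are Bedford–Taylor products.*

*(b) If $X$ is Kähler and $\gamma$ is smooth and closed, then $\lim_m\int_X(T_m+\gamma)^{n-j}\wedge\gamma^j$ exists. It is the same for all sequences satisfying conditions 1 and 2 of §3.1.*

The limit in (b) is thus the intersection number of positive currents introduced by J. Cao [Cao14]; see also [Dem15].

**Proof.** (a) We have $\varphi\le\psi_m\le(\sup_{l\ge m}\psi_l)^*$, and the last sequence decreases to $\varphi$. So the $\psi_m$ are uniformly bounded and converge to $\varphi$ in capacity. Bedford–Taylor products are continuous along such sequences [Xin96].

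(b) Take $\omega$ Kähler, and put $\beta=\theta+\gamma+\varepsilon\omega$. For a $\beta$-psh function $\psi$ with analytic singularities, put $J(\psi)=\int(\beta+dd^c\psi)^{n-j}\wedge\gamma^j$.

The functional $J$ is monotone for $\preceq$. Indeed, let $\psi\preceq\psi'$. On a common resolution $\pi$, the two currents become $\alpha+[D]$ and $\alpha'+[D']$, with $\alpha,\alpha'$ smooth and semipositive and $D\ge D'$. By Stokes' formula,
$$J(\psi')-J(\psi)=\int_{D-D'}\sum_{l=0}^{n-j-1}\alpha^l\wedge\alpha'^{\,n-j-1-l}\wedge\pi^*\gamma^j\ge0 .$$

Now let $(\psi_m)$ and $(\psi'_l)$ be two sequences as in (b). For $l$ large and $c<1$ rational and close to $1$, the function $c\psi'_l$ is $\beta$-psh. Lemma 1.1 and condition 1 give $\psi_m\preceq c\psi'_l$ for large $m$. Letting $c\to1$, we find $\limsup_mJ(\psi_m)\le J(\psi'_l)$. By symmetry, both sequences of integrals converge to the same limit. Let $\varepsilon\to0$ and use (4). ∎

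**Example.** Let $0\le q<n$ and $X=(\mathbb P^1)^n$. Take $L=\mathcal O(1,\dots,1,-1,\dots,-1)$ with $q$ negative entries, and $F$ trivial. Use the weight $\log\max(1,|z|^2)$ on the positive factors and the dual Fubini–Study metric on the others. Let $\gamma$ be the sum of the Fubini–Study forms of the negative factors.

The metric is Lipschitz and $T_{ac}=-\gamma$, so all the Morse integrals of $T_{ac}$ vanish. Proposition 3.2(a) gives $\mu_q=n!$ and $\mu_j=0$ for $j\ne q$. The only nonzero cohomology group is in degree $q$, and it has dimension $(k+1)^{n-q}(k-1)^q$. Hence every inequality in Theorem B is an equality, and the coefficient of $\mu_q$ in (ii) cannot be lowered.

## 4. A characterization of the bounded mass property

### 4.1. Statement of the results

**Theorem C.** *For a compact complex manifold $X$, the following are equivalent:*

*(i) $X$ has the bounded mass property;*

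*(ii) the conclusion of Theorem A holds for all $L$, $F$, $\varphi$ and $(\psi_m)$;*

*(iii) $\dim H^1(X,\mathcal I(k\varphi))=O(k^n)$ for every quasi-psh $\varphi$.*

*If they fail, there is an $\omega$-psh function $\varphi$ such that $k^{-n}h^1_k(\varphi)\to\infty$ for all $L$ and $F$.*

One could still hope that (5) holds on every manifold, with a right side that may be infinite. This is false too.

**Theorem D.** *Let $Y$ be a compact manifold of dimension $n-1$ without the bounded mass property, for instance the Hopf threefold. Let $X=Y\times\mathbb P^1$, let $L={\rm pr}_2^*\mathcal O(1)$, and let $F$ be trivial. There are a quasi-psh weight $\varphi$ and a regularization $(T_m)$ such that*
$$T_{ac}^n=0,\qquad\int_X|T_m^n|\to0,\qquad k^{-n}h^1_k(\varphi)\to\infty .$$

### 4.2. Proof of Theorem C

Theorem A shows that (i) implies (ii). Applying (ii) to Demailly's sequence and using Bonavero's theorem gives (iii). It remains to construct $\varphi$ when $\overline{\rm vol}(\omega)=\infty$.

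We first convert mass into isolated poles. Fix a function $\xi$ with compact support in the unit ball of $\mathbb C^n$, equal to $\log|z|^2$ near $0$ and smooth elsewhere. It satisfies $dd^c\xi\ge-C_ndd^c|z|^2$.

Let $u$ be smooth with $\omega_u=\omega+dd^cu>0$. For small $\rho$, a maximal separated set for $\omega_u$ provides $N\ge c_n\rho^{-2n}\int\omega_u^n$ disjoint coordinate balls $\{|z_a|<\rho\}$ on which $dd^c|z_a|^2\le2\omega_u$. With $\nu=\rho^2/(2C_n)$, the function
$$u+\nu\sum_a\xi(z_a/\rho)$$
is $\omega$-psh. It is smooth except for $N$ poles of type $\nu\log|z|^2$, and $N\nu^n\ge c'_n\int\omega_u^n$.

For each $s\ge1$, we can thus find such a function $u_s$, normalized by $\sup u_s=0$, with $N_s(2^{-s}\nu_s)^n\ge s$. Normalized $\omega$-psh functions form a compact subset of $L^1$ and have uniformly bounded Lelong numbers. Hence
$$\varphi=\sum_{s\ge1}2^{-s}u_s$$
is $\omega$-psh, and its Lelong numbers vanish outside the countable set of poles of the $u_s$. By Skoda's integrability theorem, the support of $\mathcal O_X/\mathcal I(k\varphi)$ is countable. Being compact and analytic, it is finite. Let $\ell_k$ be the length of this sheaf.

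Since $\varphi\le2^{-s}u_s$, at each pole of $u_s$ we have
$$\mathcal I(k\varphi)\subset\mathfrak m^{\lfloor k2^{-s}\nu_s\rfloor-n+1}$$
for large $k$. So $\liminf_k k^{-n}\ell_k\ge s/n!$ for every $s$, that is, $k^{-n}\ell_k\to\infty$. The long exact sequence gives
$$h^1_k(\varphi)\ge r\ell_k-\dim H^0(X,L^k\otimes F)=r\ell_k-O(k^n).$$
This proves the last assertion, and shows that (iii) implies (i). ∎

### 4.3. Proof of Theorem D

Let $\varphi_Y$ be given by Theorem C on $Y$. Choose $k_1<k_2<\cdots$ such that
$$\dim H^1(Y,\mathcal I(k\varphi_Y))\ge4^sk^{n-1}\quad\text{for }k\ge k_s .$$
Take disjoint sets $P_s\subset\mathbb P^1$ with $k_{s+1}$ points each, and put $a_p=2^{-s}/k_{s+1}$ for $p\in P_s$. Then $\sum a_p=1$. Let $g_p$ be the function with $\omega_{FS}+dd^cg_p=\delta_p$ and $\sup g_p=0$. Define
$$\tau=\sum_pa_pg_p,\qquad\tau_s=\sum_{p\in P_1\cup\dots\cup P_s}a_pg_p,\qquad\varphi=\varphi_Y+\tau .$$
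We take for $h_0$ the Fubini–Study metric. The measure $\omega_{FS}+dd^c\tau$ is atomic. So $T_{ac}$ is pulled back from $Y$, and $T_{ac}^n=0$.

On $\mathbb P^1$ we have $\mathcal I(k\tau)=\mathcal O(-\sum\lfloor ka_p\rfloor p)$. If $k_s\le k<k_{s+1}$, the points of $P_s$ do not contribute, so $\mathcal O(k)\otimes\mathcal I(k\tau)$ has degree at least $2^{-s}k$. By the product formula [DEL00, Theorem 2.6],
$$\mathcal I(k\varphi)={\rm pr}_1^*\mathcal I(k\varphi_Y)\cdot{\rm pr}_2^*\mathcal I(k\tau).$$
The Künneth formula gives $h^1_k(\varphi)\ge4^sk^{n-1}\cdot2^{-s}k=2^sk^n$.

Let $(dd^c\psi_{Y,m})$ be a regularization of $dd^c\varphi_Y$, and put $\psi_m=\psi_{Y,m}+\tau_{s(m)}$ with $s(m)\to\infty$. We have $\varphi^{(l)}\sim\varphi_Y^{(l)}+\tau^{(l)}$, and $\tau_s\preceq\tau^{(l)}$ as soon as $2^s>l$. So $(\psi_m)$ is asymptotically equisingular to $\varphi$, and it defines a regularization of $T$.

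Outside the poles, $T_m=dd^c\psi_{Y,m}+2^{-s(m)}\omega_{FS}$. Therefore
$$\int_X|T_m^n|=n\,2^{-s(m)}\int_Y\big|(dd^c\psi_{Y,m})^{n-1}\big| ,$$
which tends to $0$ if $s(m)$ grows fast enough. ∎

### 4.4. Some comments

Outside the cases of Proposition 3.2, we do not claim that the $\mu_j$ are independent of the regularization. Theorem B holds for each choice.

The examples of this section give no information about positive currents. For $T\ge0$, we do not know whether $h^q_k(\varphi)=o(k^n)$ for $q\ge1$ on manifolds without the bounded mass property.
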